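\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Net}{\mathcal N}
\newcommand{\Grid}{\mathcal G}
\newcommand{\Part}{\mathcal P}
\newcommand{\md}{\mathsf m_d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\KL}{KL}

\title{The Tukey median is asymptotically efficient in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
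\maketitle

\begin{abstract}
The Tukey median is affine equivariant and has the optimal error rate under contamination, but its accuracy on clean data has been known only up to a constant factor. In dimension one it is the sample median, whose Gaussian efficiency is $2/\pi$. We prove that this loss disappears in high dimensions. If $d\to\infty$ and $d/n\to0$, every Tukey median of $n$ Gaussian observations in $\R^d$ lies within $o_P(\sqrt{d/n})$ of the sample mean. The estimator therefore attains the minimax risk with the exact constant, and its efficiency tends to one. The expansion survives $o(\sqrt{nd})$ adversarial outliers and extends to elliptical laws without moment assumptions. The proof uses a coarsely Lipschitz bound, obtained by counting the samples that switch sides of a hyperplane, to compare the discontinuous empirical depth with a spherical spin glass in an external field. Disorder chaos then shows that no field, even one chosen after seeing the data, lowers the maximum of this spin glass to first order.
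\end{abstract}

\section{Introduction}

Robust estimators usually pay for their robustness when the data are clean. The oldest example is the sample median, whose asymptotic variance under a Gaussian law is $\pi/2$ times that of the sample mean. In several dimensions, the standard affine equivariant median is the deepest point of Tukey \cite{Tukey}. Its breakdown point, its bias and its rate of convergence are well understood \cite{DG,CT,CGR}. The multivariate counterpart of the factor $\pi/2$ is not. We determine it in high dimensions, where it turns out to equal one.

\paragraph{The problem} Given $X_1,\dots,X_n\in\R^d$, the halfspace depth of a point $\theta$ is
\[
D_n(\theta):=\min_{\|u\|=1}\ \frac1n\,\#\{i:\ip{u}{X_i-\theta}\le0\},
\]
and a \emph{Tukey median} is any maximizer $\hat\theta$ of $D_n$. Suppose that $X_i\sim N(\mu,\Sigma)$ and write $\|x\|_\Sigma:=\|\Sigma^{-1/2}x\|$. The sample mean $\bar X$ has the minimax risk $\E\|\bar X-\mu\|_\Sigma^2=d/n$. For the Tukey median, the known guarantee is $\|\hat\theta-\mu\|_\Sigma\le C\sqrt{d/n}$ with an unspecified constant \cite{CGR}. We ask two questions: $(i)$ what is the true constant, and $(ii)$ how does the efficiency of $\hat\theta$ relative to $\bar X$ behave as the dimension grows?

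\paragraph{Motivation} Efficiency is one of the classical criteria for comparing robust estimators, since it tells us which fraction of a clean sample is wasted. For the Tukey median with $d\ge2$, the limit law is known only implicitly, as the solution of a min--max problem for a Gaussian process \cite{Nolan,BH,Masse}. To our knowledge, its variance has been studied only by simulation in low dimensions \cite{RR,SR,Zuo}, and both questions above have remained open. The answer is not obvious from the definition. Depth records only the side of a hyperplane on which each observation falls, so every single direction $u$ suffers the full univariate loss.

\paragraph{The challenge} Take $X_i=Z_i\sim N(0,I_d)$, and set $r:=\sqrt{d/n}$ and $\kappa:=\sqrt{2/\pi}$. Depth is a maximum of averaged signs:
\begin{equation}\label{eq:depth}
1-2D_n(\theta)=\max_{\|u\|=1}A_n(u,\ip u\theta),\qquad A_n(u,s):=\frac1n\sum_{i=1}^n\sgn(\ip{u}{X_i}-s).
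\end{equation}
The $L^2$ projection of $\sgn\ip uZ$ onto linear functions is $\kappa\ip uZ$. Removing it leads to
\begin{equation}\label{eq:H}
H_n(u):=\frac1{\sqrt{nd}}\sum_{i=1}^n\bigl(\sgn\ip u{Z_i}-\kappa\ip u{Z_i}\bigr),\qquad
M_n(h):=\sup_{\|u\|=1}\{H_n(u)+\ip uh\}.
\end{equation}
A formal expansion in $s$ suggests that $1-2D_n(\bar Z-rh/\kappa)\approx rM_n(h)$. Hence the Tukey median agrees with the sample mean to first order exactly when $M_n$ is minimized near $h=0$.

There are two obstacles. First, $A_n$ is a step function, so it cannot be transferred from a net to the sphere by continuity. Second, $H_n$ is not a remainder, because its supremum is of order one. For a fixed small $h$ we expect $M_n(h)-M_n(0)\asymp\|h\|^2$, but ordinary concentration confirms this only up to a failure probability $\exp(-cd\|h\|^4)$. The median chooses $h$ after seeing the data, among $e^{Cd}$ candidates, and a union bound is out of reach.

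\paragraph{Statistical accuracy} For the first obstacle we borrow the main idea of D\'iaz, Garc\'ia Trillos, L\'opez-Casta\~no and Yang \cite{DGLY}, who met a discontinuous empirical gradient while estimating orthogonal frames. They replace Lipschitz continuity by a \emph{coarsely Lipschitz} bound, whose additive term counts the samples lying in thin stripes around the switching boundaries. For halfspaces and stripes of width $w$, this bound reads
\begin{equation}\label{eq:coarse}
|A_n(v,s)-A_n(u,s)|\le
\underbrace{\frac2{nw}\sum_{i=1}^n|\ip{v-u}{Z_i}|}_{\text{Lipschitz part}}
+\underbrace{\frac2n\,\#\{i:|\ip u{Z_i}-s|\le w\}}_{\text{stripe count}}.
\end{equation}
With $w=r^2$, the stripe count contributes $O(r^2\log(1/r))=o(r)$. Thus \eqref{eq:coarse} is accurate enough to preserve leading constants. It justifies the formal expansion, and it lets us replace $H_n$ by a Gaussian field.

For the second obstacle we use that this field has no linear part. Such a field has many nearly orthogonal near-maximizers, and its maximum can be small only if all of them fail together. Lower deviations are then rare enough to pay for the union bound over $h$.

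\begin{theorem}[First-order expansion -- informal version of Theorem~\ref{thm:main}]\label{thm:inf1}
Let $X_i\sim N(\mu,\Sigma)$, with $d\to\infty$ and $d/n\to0$. Then every Tukey median satisfies
\[
\|\hat\theta-\bar X\|_\Sigma=o_P\bigl(\sqrt{d/n}\bigr),\qquad\text{and hence}\qquad
\|\hat\theta-\mu\|_\Sigma=(1+o_P(1))\sqrt{d/n}.
\]
This remains true, with $\bar X$ the clean mean, if an adversary replaces $o(\sqrt{nd})$ observations.
\end{theorem}

The ratio $n/d$ may diverge arbitrarily slowly, and no estimator can tolerate more outliers in this statement (Remark~\ref{rem:scope}). The formal version covers elliptical laws, including the multivariate Cauchy law. If the standardized one-dimensional marginal has density $f$, the squared error is $(1+o_P(1))\,d/(2\pi f(0)^2n)$. This is $2/\pi$ times the value $d/(4f(0)^2n)$ obtained by adding the asymptotic variances of $d$ univariate medians.

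\paragraph{An efficiency guarantee} The second question concerns variances, so we fix the usual equivariant choice among the Tukey medians.

\begin{theorem}[Gaussian efficiency -- informal version of Theorem~\ref{thm:eff}]\label{thm:inf2}
For Gaussian data, the barycenter of the set of Tukey medians has efficiency at least
\[
1-O\bigl((\log d)^{-2/5}+(d/n)^{1/24}\bigr)
\]
relative to the sample mean. Its linear contrasts are asymptotically normal if $d\to\infty$ and $d/n\to0$.
\end{theorem}

In particular, the classical asymptotic efficiency, in which $n\to\infty$ with $d$ fixed, tends to one as $d\to\infty$. We do not expect the exponents to be sharp.

\paragraph{Outline} After a discussion of earlier work, Section~\ref{sec:prelim} gathers standard tools and Section~\ref{sec:ass} describes the model. Section~\ref{sec:main} contains the formal statements. Section~\ref{sec:analysis} derives them from four technical results, which are proved in the appendices.

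\subsection{Related work}

\paragraph{Depth medians} Donoho and Gasko \cite{DG} found the breakdown point of the Tukey median, and Chen and Tyler \cite{CT} its influence function and maximum bias. Nolan \cite{Nolan}, Bai and He \cite{BH} and Mass\'e \cite{Masse} obtained its limit law in fixed dimension. The closest result in growing dimension is that of Chen, Gao and Ren \cite{CGR}, who proved the minimax rate $\sqrt{d/n}+\alpha$ under a fraction $\alpha$ of contamination. Refinements appear in \cite{ZJS,MS}. These bounds control the sign process through its supremum, so they cannot distinguish its linear part from $H_n$ and do not identify the constant.

\paragraph{Efficient robust estimators} The spatial median becomes efficient in high dimensions under a spherical Gaussian law \cite{Brown}, and it has an affine equivariant version \cite{HR}. Its bias under contamination, however, can grow like $\sqrt d$ \cite{LRV}. Estimators designed to achieve sharp constants are studied in \cite{MN,LV}. Our result shows that the Tukey median, which has the optimal bias rate, needs no modification to be efficient.

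\paragraph{Nonsmooth empirical criteria} Limit theory for nonsmooth estimators in growing dimension usually rests on a Bahadur representation whose remainder is uniformly small \cite{HPTZ,FHLZ}. Here the nonlinear part is as large as the linear one, and it drops out only at the optimizer. Our treatment of the discontinuities follows \cite{DGLY}. Related counts of sign changes occur in the study of random hyperplane tessellations \cite{PV}.

\paragraph{Spin glasses} Lemma~\ref{lem:chaos} follows Chatterjee's proof of disorder chaos \cite{Chat}, together with Lata\l a's interpolation \cite[Section~1.4]{Tal}. The improved concentration of averages over nearly orthogonal configurations is an idea of Subag \cite{Subag}. Lower deviations are known to be superexponentially rare in the absence of an external field \cite{Tal2,HS}. We prove the form that we need, Lemma~\ref{lem:negative}, directly and without the Parisi formula. Lemma~\ref{lem:lind} is a multiplicative variant of the Lindeberg argument for free energies \cite{CH,Chat2}. Our contribution is the reduction of depth to these objects, the control of a data-dependent external field, and the statistical conclusion.

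\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation} The letters $c,C$ denote positive absolute constants that may change between occurrences. We write $\Sph$ for the unit sphere of $\R^d$ and $\Sph'$ for that of $\R^{d-1}$, and we assume $d\ge3$. We set $\sgn(a)=1$ for $a>0$ and $\sgn(a)=-1$ for $a\le0$, so that \eqref{eq:depth} is exact. Throughout, $r=\sqrt{d/n}$, $\Lambda:=\log(1/r)$ and $\kappa=\sqrt{2/\pi}$. Either sphere has a $\delta$-net with at most $(1+2/\delta)^d$ points.

\paragraph{Halfspace depth} Depth is invariant under invertible affine maps. Its superlevel sets are closed and convex, and it vanishes outside the convex hull of the data \cite{DG}. Replacing $k$ observations changes it by at most $k/n$ at every point.

\paragraph{Gaussian processes} We use three standard results \cite{AT,BLM}.
\begin{itemize}
\item \emph{Concentration.} If $T$ is the almost surely finite supremum of a separable Gaussian process with arbitrary means and variances at most $\sigma^2$, then $\E e^{\lambda(T-\E T)}\le e^{\lambda^2\sigma^2/2}$ for all $\lambda\in\R$.
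\item \emph{Sudakov--Fernique.} If two centered Gaussian processes satisfy $\E(Q(u)-Q(v))^2\le\E(\tilde Q(u)-\tilde Q(v))^2$ for all $u,v$, then $\E\sup Q\le\E\sup\tilde Q$.
\item \emph{Dudley.} If $N(s)$ is the covering number in the $L^2$ metric of a centered Gaussian process, then the expected supremum of its increments over pairs at distance at most $s_0$ is at most $C\int_0^{s_0}\sqrt{\log(2N(s))}\,ds$.
\end{itemize}

\paragraph{Spherical fields} A \emph{mixture} is a power series $\eta(q)=\sum_{j\ge0}\eta_jq^j$ with nonnegative summable coefficients. The \emph{field} with mixture $\eta$, on $\Sph$ or $\Sph'$, is the centered Gaussian process $Q$ with covariance $\eta(\ip uv)/d$. It can be realized as $d^{-1/2}\sum_j\sqrt{\eta_j}\ip{g_j}{u^{\otimes j}}$ with independent standard Gaussian tensors $g_j$. We call it \emph{regular} if $\eta(1)\le1$ and $\E(Q(u)-Q(v))^2\le2\|u-v\|/d$. Deleting terms from the mixture preserves regularity.

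By the arcsine law, the process $H_n$ in \eqref{eq:H} has the same covariance as the field $G$ on $\Sph$ with mixture
\[
\xi(q):=\frac2\pi(\arcsin q-q)=\sum_{j\ge3}\xi_jq^j,\qquad \xi_3=\frac1{3\pi},\qquad \xi(1)<1.
\]
This field is regular, because $\xi(1)-\xi(\ip uv)\le\frac2\pi\arccos\ip uv\le\|u-v\|$. We put $\md:=\E\max_{\Sph}G$. Appendix~\ref{app:aux} shows that $c\le\md\le C$.

\paragraph{Partition functions} For a probability measure $\nu$ on a sphere, $b>0$ and a bounded measurable function $F$, let
\[
\Part_b(F):=\int e^{bdF}\,d\nu,\qquad d\nu_F:=\frac{e^{bdF}}{\Part_b(F)}\,d\nu .
\]
The Gibbs variational principle states that, over probability measures $\sigma$,
\begin{equation}\label{eq:gibbs}
\frac{\log\Part_b(F)}{bd}=\max_\sigma\Bigl\{\int F\,d\sigma-\frac{\KL(\sigma\|\nu)}{bd}\Bigr\},
\end{equation}
and that the maximum is attained at $\sigma=\nu_F$.

\section{Assumptions}\label{sec:ass}

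Our model is the usual elliptical one, with a condition on the marginal density near its center.

\begin{assumption}[\textbf{Elliptical symmetry}]\label{ass:ell}
We have $X_i=\mu+\Sigma^{1/2}Y_i$, where $\Sigma$ is positive definite and $Y_1,\dots,Y_n$ are i.i.d.\ with a rotation invariant law.
\end{assumption}

\begin{assumption}[\textbf{Marginal density}]\label{ass:dens}
For a unit vector $u$, the variable $\ip u{Y_1}$ has a density $f$ with $f(0)=(2\pi)^{-1/2}$. For some $L\ge1$, we have $|f(s)-f(0)|\le L|s|$ for all $s$.
\end{assumption}

The value of $f(0)$ is a normalization, since any positive value can be brought to it by rescaling $\Sigma$.

\begin{example}
Gaussian laws satisfy both assumptions with $L=1$. A multivariate Student law with a fixed number of degrees of freedom has a marginal that does not depend on $d$. It therefore satisfies them with $L$ independent of $d$.
\end{example}

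We compare the median with the mean of a Gaussian sample that has the same directions as the data. Let $\chi_i$ be independent chi variables with $d$ degrees of freedom, independent of the data. If the $Y_i$ are standard Gaussian, take $\chi_i=\|Y_i\|$ instead. Define
\[
V_i:=\chi_i/\|Y_i\|,\qquad Z_i:=V_iY_i,\qquad \theta^\circ:=\mu+\Sigma^{1/2}\bar Z .
\]
In both cases the $Z_i$ are i.i.d.\ $N(0,I_d)$, and $(\chi_i,V_i)$ is independent of $Z_i/\|Z_i\|$. Thus $n\|\theta^\circ-\mu\|_\Sigma^2$ is chi-squared with $d$ degrees of freedom. For Gaussian data, $\theta^\circ=\bar X$.

\section{Main results}\label{sec:main}

\paragraph{First-order expansion} The first theorem locates every point of nearly maximal depth.

\begin{theorem}[Expansion of the Tukey median]\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Suppose that Assumptions~\ref{ass:ell} and~\ref{ass:dens} hold, that $\eps\in(0,1]$, and that
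\[
\log d\ge C\eps^{-5}\qquad\text{and}\qquad n\ge CL^2\eps^{-48}d .
\]
Then, with probability at least $1-C\exp(-c\eps^6d)$, the following hold simultaneously.
\begin{enumerate}
\item \textbf{(Deep points)} Every $\theta$ with $D_n(\theta)\ge D_n(\theta^\circ)-c\eps^3\sqrt{d/n}$, and in particular every Tukey median, satisfies $\|\theta-\theta^\circ\|_\Sigma\le\eps\sqrt{d/n}$.
\item \textbf{(Outliers)} The same bound holds for every Tukey median of every sample obtained by replacing at most $\frac c2\eps^3\sqrt{nd}$ observations.
\item \textbf{(Maximal depth)} $\bigl|\max_\theta D_n(\theta)-\frac12+\frac12\md\sqrt{d/n}\bigr|\le C\eps^3\sqrt{d/n}$.
\end{enumerate}
\end{theorem}

Letting $\eps\to0$ slowly gives Theorem~\ref{thm:inf1}.

\paragraph{Efficiency} The Tukey medians form a compact convex set. Its barycenter, taken with respect to Lebesgue measure on its affine hull, is an affine equivariant Tukey median.

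\begin{theorem}[Gaussian efficiency]\label{thm:eff}
Let $X_i\sim N(\mu,\Sigma)$ be i.i.d., with $d\ge C$ and $n\ge Cd$, and let $\hat\theta$ be the barycenter of the Tukey medians. Then $\hat\theta-\bar X$ is centered, independent of $\bar X$, and has covariance $\delta_{n,d}\Sigma/n$, where
\[
\delta_{n,d}\le C\bigl((\log d)^{-2/5}+(d/n)^{1/24}\bigr).
\]
Consequently, $\E\|\hat\theta-\mu\|_\Sigma^2=(1+\delta_{n,d})\,d/n$, and the efficiency of $\hat\theta$ is $1/(1+\delta_{n,d})$. For every $v\ne0$, the law of $\sqrt n\ip v{\hat\theta-\mu}/\sqrt{v^\top\Sigma v}$ is within $2$-Wasserstein distance $\sqrt{\delta_{n,d}}$ of $N(0,1)$.
\end{theorem}

\begin{remark}[Scope]\label{rem:scope}
The order $\sqrt{nd}$ of the outlier budget is optimal. Two standard Gaussian laws whose means differ by $\alpha r$ are at total variation distance at most $\alpha r/2$. With high probability, replacing $\alpha\sqrt{nd}$ observations therefore turns a sample from one into a sample from the other, while the clean means differ by at least $(\alpha-o(1))r$.

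Some lower bound on $n/d$ is also necessary, since for $n\le d+1$ every observation is a Tukey median. We do not determine the error when $n/d$ is a fixed constant, nor the exact efficiency in a given dimension.
\end{remark}

\section{Analysis}\label{sec:analysis}

By affine equivariance we take $\mu=0$ and $\Sigma=I_d$. Then $\theta^\circ=\bar Z$ and
\[
A_n(u,s)=\frac1n\sum_{i=1}^n\sgn(\ip u{Z_i}-sV_i).
\]
We first reduce depth to the function $M_n$ of \eqref{eq:H}. We then bound $M_n(0)$ from above and $M_n(h)$ from below, uniformly in $h$.

\subsection{Switching samples and the coarsely Lipschitz property}

Suppose that $r\le1/6$. Before seeing the data, fix an $r^4$-net $\Net\subset\Sph$ with $|\Net|\le e^{5d\Lambda}$, and let $\Grid:=r^2\mathbb Z\cap[-6r,6r]$.

\begin{proposition}[Coarsely Lipschitz bound and linear drift]\label{prop:coarse}
Suppose that Assumptions~\ref{ass:ell} and~\ref{ass:dens} hold and that $6Lr\le1$. With probability at least $1-Ce^{-d}$, we have $\|\bar Z\|\le3r$ and, for all $v\in\Sph$,
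\begin{align}
|A_n(v,s)-A_n(u,s)|&\le6r^{-2}\|v-u\|+24r^2\Lambda &&(u\in\Net,\ s\in\Grid),\label{eq:cl1}\\
|A_n(v,s)-A_n(v,0)+\kappa s|&\le C\bigl(r^{3/2}\sqrt\Lambda+Lr^2\bigr) &&(|s|\le5r).\label{eq:cl2}
\end{align}
\end{proposition}

The proof is in Appendix~\ref{app:switch}. We record two consequences on this event. Put $\theta_h:=\bar Z-rh/\kappa$, so that $A_n(u,0)-\kappa\ip u{\theta_h}=r(H_n(u)+\ip uh)$. If $\|h\|\le1$, then $\|\theta_h\|\le5r$, and \eqref{eq:depth} and \eqref{eq:cl2} give
\begin{equation}\label{eq:lin}
\Bigl|\frac{1-2D_n(\theta_h)}r-M_n(h)\Bigr|\le C\bigl(\sqrt{r\Lambda}+Lr\bigr).
\end{equation}
Moreover, \eqref{eq:cl1} with $s=0$ gives
\begin{equation}\label{eq:net}
M_n(0)\le\max_{u\in\Net}H_n(u)+Cr\Lambda .
\end{equation}

\subsection{Comparison with the Gaussian field}

Our union bound over $h$ requires exponentially small probabilities. We therefore compare moments of partition functions multiplicatively. The proof is in Appendix~\ref{app:lind}.

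\begin{lemma}[Multiplicative Lindeberg comparison]\label{lem:lind}
For every probability measure $\nu$ on $\Sph$, every $0<b\le1/r$ and every $\gamma\in[-1,1]$,
\[
\bigl|\log\E\,\Part_b(H_n)^\gamma-\log\E\,\Part_b(G)^\gamma\bigr|\le Cb^3rd .
\]
\end{lemma}

\begin{proposition}[Upper bound at the sample mean]\label{prop:upper}
If $\zeta\in(0,1]$ and $r\le c\zeta^8$, then $\PP(M_n(0)>\md+\zeta)\le Ce^{-\zeta^2d/16}$.
\end{proposition}

\begin{proof}
Let $\nu$ be uniform on $\Net$, and take $b=r^{-1/4}$ and $\gamma=\zeta/(2b)$. By Gaussian concentration,
\[
\E\,\Part_b(G)^\gamma\le\E e^{\zeta d\max G/2}\le\exp\bigl(d(\zeta\md/2+\zeta^2/8)\bigr).
\]
Lemma~\ref{lem:lind} and Markov's inequality yield
\[
\PP\Bigl(\frac{\log\Part_b(H_n)}{bd}>\md+\frac\zeta2\Bigr)\le\exp\bigl(d(-\zeta^2/8+Cr^{1/4})\bigr)\le e^{-\zeta^2d/16}.
\]
Also, $\max_\Net H_n\le(bd)^{-1}\log\Part_b(H_n)+5\Lambda/b$. Since $H_n$ depends only on the $Z_i$, we may use \eqref{eq:net} for the Gaussian model, where $L=1$. It remains to note that $5\Lambda r^{1/4}+Cr\Lambda\le Cr^{1/8}\le\zeta/2$.
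\end{proof}

\subsection{Uniform control of the external field}

To bound $M_n(h)$ from below, we look for a near-maximizer of $H_n$ that leans toward $h$. For $e\in\Sph$, consider the band $B_t(e):=\{u\in\Sph:\ip ue=t\}$. The quantity $\beta(t):=\E\max_{B_t(e)}G$ does not depend on $e$. Leaning by $t$ gains about $t\|h\|$, and the next lemma says that it can be done at a quadratic cost.

\begin{lemma}[A band with quadratic cost]\label{lem:band}
There is an absolute constant $c_*>0$ such that, if $\rho\in(0,1]$ and $d\ge C\rho^{-5}$, then some $t\in[c_*\rho,\rho]$ satisfies $\beta(t)\ge\md-Ct^2$.
\end{lemma}

\begin{lemma}[Negative moment without a linear term]\label{lem:negative}
Let $Q$ be a regular field on $\Sph'$ with $\eta_0=\eta_1=0$, and let $\nu$ be uniform on $\Sph'$. If $\zeta\in(0,1/2]$, $b\ge C\zeta^{-1}\log(1/\zeta)$ and $\log d\ge C\zeta^{-1}\log^2b$, then
\[
\E\,\Part_b(Q)^{-1}\le\exp\bigl(-bd\,(\E\max Q-\zeta)\bigr).
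\]
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:gauss}. Ordinary concentration would leave an extra factor $e^{Cb^2d}$ in Lemma~\ref{lem:negative}. Its absence is what allows us to treat all $h$ at once.

\begin{proposition}[Lower bound for all fields]\label{prop:lower}
There is an absolute constant $\rho_0\in(0,1/576]$ with the following property. If $0<\rho\le\rho_0$, $\log d\ge C\rho^{-5/2}$ and $r\le c\rho^8$, then there is a deterministic $t\in[c_*\rho,\rho]$ such that, with probability at least $1-e^{-d}$,
\[
M_n(h)\ge\md+\tfrac12t\|h\|-3t^{3/2}\qquad\text{for all }h\in\R^d.
\]
\end{proposition}

\begin{proof}
Take $t$ from Lemma~\ref{lem:band} and set $b:=t^{-5/2}$. Below, $\rho_0$ is assumed small enough.

\emph{The field on one band.} Fix $e\in\Sph$ and let $\nu$ be uniform on $B_t(e)$. Identify this band with $\Sph'$ through $u=te+\sqrt{1-t^2}\,v$. The restriction of $G$ is then the regular field with mixture $\eta(q)=\xi(t^2+(1-t^2)q)$. Its first two coefficients satisfy
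\[
\eta_0=\xi(t^2)\le t^6,\qquad \eta_1=(1-t^2)\,\xi'(t^2)\le t^4 .
\]
Write the restriction as $Q+Q'$, where $Q'$ has mixture $\eta_0+\eta_1q$ and $Q$ is independent of $Q'$. Since $\E\max Q'\le\sqrt{\eta_1}\le t^2$, we have $\E\max Q\ge\md-Ct^2$. Lemma~\ref{lem:negative} applies with $\zeta=t^2$, because $b\ge Ct^{-2}\log(1/t)$ and $\log d\ge Ct^{-2}\log^2b$. It gives
\[
\E\,\Part_b(Q)^{-1}\le e^{-bd(\md-C_1t^2)}
\]
for an absolute constant $C_1$.

By Jensen's inequality, $\Part_b(Q+Q')\ge\Part_b(Q)\exp(bd\int Q'\,d\nu_Q)$. Given $Q$, the last integral is a centered Gaussian variable with variance at most $2t^4/d$. As $b^2t^4=1/t$, it follows that
\[
\E\,\Part_b(G)^{-1}\le\exp\bigl(-bd(\md-C_1t^2)+d/t\bigr).
\]

\emph{Return to the data.} Our hypothesis on $r$ makes the error in Lemma~\ref{lem:lind} at most $d$. We have $\Part_b(H_n)\le\exp(bd\sup_{B_t(e)}H_n)$ and $C_1t^2\le t^{3/2}$. Hence Markov's inequality for $\Part_b(H_n)^{-1}$ gives
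\[
\PP\Bigl(\sup_{B_t(e)}H_n<\md-3t^{3/2}\Bigr)\le\exp\bigl(-2bdt^{3/2}+d/t+d\bigr)=\exp(-d/t+d).
\]

\emph{All directions.} Take a union bound over $e$ in a $(t/2)$-net of $\Sph$ with at most $(5/t)^d$ points. The total failure probability is at most $e^{-d}$, since $1/t\ge2+\log(5/t)$. Given $h$, choose $e$ in the net within distance $t/2$ of the direction of $h$, and any $e$ if $h=0$. Then $\ip uh\ge t\|h\|/2$ for all $u\in B_t(e)$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Apply Proposition~\ref{prop:lower} with $\rho=\rho_0\eps^2$, and set $\zeta:=t\eps/16$. Then $c\eps^3\le\zeta\le\eps^3$. Also $\sqrt t\le\eps/24$, so $3t^{3/2}\le2\zeta$. The hypotheses of the theorem give $r\le c\eps^{24}/L$ with $c$ as small as we wish. Thus Propositions~\ref{prop:coarse}, \ref{prop:upper} and~\ref{prop:lower} all apply, and the right side of \eqref{eq:lin} is at most $\zeta/2$. Their conclusions hold together with probability at least $1-C\exp(-c\eps^6d)$, and we work on this event.

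At the center we have
\begin{equation}\label{eq:center}
1-2D_n(\bar Z)\le r\bigl(\md+\tfrac32\zeta\bigr).
\end{equation}
If $\|\theta-\bar Z\|=\eps r$, then $\theta=\theta_h$ with $\|h\|=\kappa\eps\ge3\eps/4$. Therefore $M_n(h)\ge\md+6\zeta-2\zeta$, and \eqref{eq:lin} gives $1-2D_n(\theta)\ge r(\md+\frac72\zeta)$. Comparing with \eqref{eq:center}, we find
\[
D_n(\theta)\le D_n(\bar Z)-\zeta r\qquad\text{whenever }\|\theta-\bar Z\|=\eps r .
\]
The convex set $\{\theta:D_n(\theta)\ge D_n(\bar Z)-\zeta r/2\}$ thus contains $\bar Z$ and misses this sphere. It lies inside the ball, which proves part~1.

If $k$ observations are replaced, any Tukey median $\tilde\theta$ of the new sample has $D_n(\tilde\theta)\ge D_n(\bar Z)-2k/n$. Part~2 therefore follows from part~1.

Finally, every Tukey median of the original sample equals $\theta_h$ for some $\|h\|\le1$. Proposition~\ref{prop:lower} and \eqref{eq:lin} then give $1-2\max D_n\ge r(\md-\frac52\zeta)$. Together with \eqref{eq:center}, this proves part~3. \qed

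\subsection{Proof of Theorem~\ref{thm:eff}}

By translation equivariance, $\hat\theta-\bar Z$ is a function of the residuals $Z_i-\bar Z$, so it is independent of $\bar Z$. By orthogonal equivariance its law is rotation invariant. It remains to bound $\delta_{n,d}=r^{-2}\E\|\hat\theta-\bar Z\|^2$.

We begin with a fourth moment. Let $\Phi$ be the standard normal distribution function, and put $\Delta:=\sup_{u,s}|A_n(u,s)-1+2\Phi(s)|$. Halfspaces have VC dimension $d+1$, so $\E\Delta\le Cr$ \cite[Section~8.3]{Ver}. The bounded differences inequality then gives $\E\Delta^4\le Cr^4$ and $\PP(\Delta>1/4)\le e^{-cn}$.

Use $D_n(\hat\theta)\ge D_n(0)$ and take $u=-\hat\theta/\|\hat\theta\|$ in \eqref{eq:depth}. This gives $2\Phi(\|\hat\theta\|)-1\le2\Delta$, so $\|\hat\theta\|\le4\Delta$ when $\Delta\le1/4$. In all cases $\|\hat\theta\|\le\max_i\|Z_i\|$. By Cauchy--Schwarz,
\[
\E\|\hat\theta\|^4\le Cr^4+C(nd^4)^{1/2}e^{-cn/2}\le Cr^4,
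\]
and hence $\E\|\hat\theta-\bar Z\|^4\le Cr^4$.

Now apply Theorem~\ref{thm:main} with $\eps=C\max\{(\log d)^{-1/5},(d/n)^{1/48}\}\le1$. Another use of Cauchy--Schwarz gives $\delta_{n,d}\le\eps^2+Ce^{-c\eps^6d}\le C\eps^2$. The last two assertions follow from the decomposition $\hat\theta=\bar X+(\hat\theta-\bar X)$. \qed

\section*{AI disclaimer}
This manuscript was written by an AI system. Its proofs have not been reviewed by a human, and it reports no numerical experiments.

\appendix

\section{Auxiliary estimates for regular fields}\label{app:aux}

\begin{lemma}[Size and continuity]\label{lem:reg}
A regular field $Q$ with $\eta(1)=a^2>0$ has a continuous version. For $\delta\in(0,1]$,
\[
\E\sup_{\|u-v\|\le\delta}|Q(u)-Q(v)|\le C\sqrt{\delta\log(e/\delta)},\qquad
\bigl(\E\sup|Q|^2\bigr)^{1/2}\le Ca\sqrt{\log(e/a)} .
\]
\end{lemma}

\begin{proof}
A Euclidean ball of radius $s^2/2$ has radius at most $s/\sqrt d$ in the $L^2$ metric of $Q$. Hence $N(s/\sqrt d)\le(1+4/s^2)^d$. For $s_0\le2$, Dudley's integral up to $s_0/\sqrt d$ is therefore at most $Cs_0\sqrt{\log(4/s_0)}$. The choice $s_0=\sqrt{2\delta}$ gives continuity and the first bound. The choice $s_0=2a$ gives the second bound for the first moment, and Gaussian concentration extends it to the second moment.
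\end{proof}

In particular, $\md\le C$. Let $\ell(u):=\ip gu/\sqrt d$, where $g\sim N(0,I_d)$ is independent of $G$. Since $1-q^3\ge\frac34(1-q)$ on $[-1,1]$, the cubic term of $\xi$ alone gives
\begin{equation}\label{eq:inc}
\E(G(u)-G(v))^2\ge\frac{\|u-v\|^2}{4\pi d}=\frac1{4\pi}\,\E(\ell(u)-\ell(v))^2 .
\end{equation}
By Sudakov--Fernique, $\md\ge\E\|g\|/\sqrt{4\pi d}\ge c$.

\section{Proof of Proposition~\ref{prop:coarse}}\label{app:switch}

We have $|\Grid|\le13/r\le e^{3\Lambda}$, so $|\Net\times\Grid|\le e^{8d\Lambda}$. The $n\times d$ matrix with rows $Z_i$ has norm at most $\sqrt n+\sqrt d+\sqrt{2d}\le3\sqrt n$ with probability at least $1-e^{-d}$; see \cite[Section~7.3]{Ver}. With the same probability, $\|\bar Z\|\le3r$. On the first event,
\begin{equation}\label{eq:op}
\frac1n\sum_{i=1}^n|\ip x{Z_i}|\le3\|x\|\qquad\text{for all }x\in\R^d.
\end{equation}

\emph{Stripe counts.} For $(u,s)\in\Net\times\Grid$, let
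\[
S(u,s):=\#\{i:|\ip u{Z_i}-sV_i|\le r^2\}.
\]
Given $(\chi_i,V_i)$, the variable $\ip u{Z_i}$ is a coordinate of a uniform point on a sphere. Since $d\ge3$, its conditional density is largest at zero. The average of these maximal values is the standard normal density at zero. Each sample therefore falls in the stripe with probability at most $2r^2/\sqrt{2\pi}\le r^2$, and $S(u,s)$ is binomial with mean at most $d$. By Chernoff's bound,
\[
\PP\bigl(S(u,s)\ge12d\Lambda\bigr)\le e^{(e-1)d-12d\Lambda}\le e^{-10d\Lambda}.
\]
So all the counts are at most $12d\Lambda$, except with probability $e^{-d}$.

\emph{Switching samples.} Suppose that the $i$th sign differs between $(u,s)$ and $(v,s)$. Then $|\ip u{Z_i}-sV_i|\le|\ip{v-u}{Z_i}|$. Either the sample lies in the stripe, or $|\ip{v-u}{Z_i}|>r^2$. By \eqref{eq:op}, the second case occurs for at most $3n\|v-u\|/r^2$ samples. Each switch changes $A_n$ by $2/n$, which proves \eqref{eq:cl1}.

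\emph{Drift on the net.} For $(u,s)\in\Net\times\Grid$, the difference $A_n(u,s)-A_n(u,0)$ is an average of i.i.d.\ variables bounded by $2$. Their mean is $-2\int_0^sf$, which is within $Ls^2$ of $-\kappa s$. They are nonzero with probability $|\int_0^sf|\le|s|\le6r$. Bernstein's inequality shows that, except with probability $2e^{-10d\Lambda}$,
\[
|A_n(u,s)-A_n(u,0)+\kappa s|\le C\bigl(r^{3/2}\sqrt\Lambda+r^2\Lambda+Lr^2\bigr).
\]
We take a union bound over $\Net\times\Grid$ and note that $r^2\Lambda\le r^{3/2}\sqrt\Lambda$.

\emph{Extension.} Every $v\in\Sph$ is within $r^4$ of some $u\in\Net$. Applying \eqref{eq:cl1} at $s$ and at $0$ extends the last bound to all $v\in\Sph$ and $s\in\Grid$. Any $s\in[-5r,5r]$ lies between two points of $\Grid$ at distance $r^2$ from each other. Since $A_n(v,\cdot)$ is nonincreasing, \eqref{eq:cl2} follows. \qed

\section{Proof of Lemma~\ref{lem:lind}}\label{app:lind}

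Put $\lambda:=br\le1$. Then $bdH_n=\lambda\sum_iF_i$, where $F_i(u)=\sgn\ip u{Z_i}-\kappa\ip u{Z_i}$. Likewise, $bdG$ has the law of $\lambda\sum_iF_i'$, where the $F_i'$ are independent copies of $\sqrt d\,G$. Both $F_i$ and $F_i'$ are centered with covariance $\xi(\ip uv)$. Both also satisfy $\sup_u\E e^{14|F(u)|}\le C$.

We replace $F_i$ by $F_i'$, one index at a time. Condition on the other $n-1$ summands, and let $\sigma$ be the Gibbs measure that they define. Up to a positive factor that depends only on those summands, the conditional expectation of $\Part_b^\gamma$ equals $\psi_F(\lambda)$, where $F\in\{F_i,F_i'\}$ and
\[
\psi_F(x):=\E\,p(x)^\gamma,\qquad p(x):=\int e^{xF}\,d\sigma .
\]
We have $\psi_F(0)=1$, $\psi_F'(0)=0$ and
\[
\psi_F''(0)=\gamma\,\xi(1)+\gamma(\gamma-1)\iint\xi(\ip uv)\,d\sigma(u)\,d\sigma(v).
\]
These values are the same for both choices of $F$.

Let $U:=\int e^{2|F|}\,d\sigma\ge1$. For $x\in[0,1]$, Jensen's inequality gives $U^{-1}\le p(x)\le U$. Also $|p^{(j)}(x)|\le j!\,U$ for $j\le3$. Since
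\[
(p^\gamma)'''=\gamma p^{\gamma-1}p'''+3\gamma(\gamma-1)p^{\gamma-2}p'p''+\gamma(\gamma-1)(\gamma-2)p^{\gamma-3}(p')^3,
\]
we obtain $|(p^\gamma)'''|\le CU^7\le C\int e^{14|F|}\,d\sigma$. Thus $|\psi_F'''|\le C$ on $[0,1]$. Moreover, $\psi_F\ge\E U^{-1}\ge1/\E U\ge c$.

Taylor's formula now gives $|\log\psi_{F_i}(\lambda)-\log\psi_{F_i'}(\lambda)|\le C\lambda^3$, uniformly in $\sigma$. Each replacement therefore changes $\E\,\Part_b^\gamma$ by a factor in $[e^{-C\lambda^3},e^{C\lambda^3}]$. The lemma follows because $n\lambda^3=b^3rd$. \qed

\section{Technical proofs for the Gaussian field}\label{app:gauss}

\subsection{Proof of Lemma~\ref{lem:band}}

Fix $e\in\Sph$. For $\lambda\in(0,1]$, let
\[
m(\lambda):=\E\max_u\{G(u)+\lambda\ip ue\},\qquad \tilde m(\lambda):=\E\max(G+\lambda\ell),
\]
with $\ell$ as in Appendix~\ref{app:aux}. Condition on $g$ and use the rotation invariance of $G$. This gives
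\[
|m(\lambda)-\tilde m(\lambda)|\le\lambda\,\E\bigl|\|g\|/\sqrt d-1\bigr|\le\lambda\sqrt{2/d}.
\]

\emph{Quadratic response.} By \eqref{eq:inc} and Sudakov--Fernique,
\[
\tilde m(\lambda)\le\sqrt{1+4\pi\lambda^2}\,\md\le\md+C\lambda^2 .
\]
For a lower bound, split $G=G_\le+G_>$ into its terms of degree at most $k$ and greater than $k$. By Lemma~\ref{lem:reg} and $\md\ge c$, we can fix an absolute constant $k$ with $\E\max G_>\le\md/2$. Since $1-q^j\le j(1-q)$ on $[-1,1]$,
\[
\E(G_\le(u)-G_\le(v))^2\le k\,\E(\ell(u)-\ell(v))^2 .
\]
Set $a:=\sqrt{1+\lambda^2/k}$. Sudakov--Fernique gives $\tilde m(\lambda)\ge\E\max(G_>+aG_\le)$. Now $G_>+aG_\le=aG-(a-1)G_>$, so
\[
\tilde m(\lambda)\ge a\md-(a-1)\md/2\ge\md+c\lambda^2 .
\]
Consequently, there are absolute constants $c_1>0$ and $C_2\ge1$ such that
\begin{equation}\label{eq:resp}
\md+c_1\lambda^2\le m(\lambda)\le\md+C_2\lambda^2\qquad\text{whenever }d\ge C\lambda^{-5}.
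\end{equation}

\emph{Choice of the band.} Let $t_j:=\cos(j\pi/d)$ for $0\le j\le d$. Every point of $\Sph$ is within distance $2/d$ of some $B_{t_j}(e)$. We use the modulus of continuity in Lemma~\ref{lem:reg}, and then Gaussian concentration for each of these $d+1$ bands, to get
\[
m(\lambda)\le\max_j\{\beta(t_j)+\lambda t_j\}+C\sqrt{\log(d)/d}.
\]
Take $\lambda:=\rho/(4C_2)$. For $d\ge C\rho^{-5}$, the last term is at most $c_1\lambda^2/2$. By \eqref{eq:resp}, some $t$ satisfies
\begin{equation}\label{eq:t}
\beta(t)+\lambda t\ge\md+c_1\lambda^2/2 .
\end{equation}
Since $\beta(t)\le\md$, we have $t\ge c_1\lambda/2$. On the other hand,
\[
\beta(t)+2\lambda t\le m(2\lambda)\le\md+4C_2\lambda^2 .
\]
Subtracting \eqref{eq:t} gives $t\le4C_2\lambda=\rho$. Finally, \eqref{eq:t} gives $\beta(t)\ge\md-\lambda t\ge\md-2t^2/c_1$. \qed

\subsection{Disorder chaos}

Let $Q$ and $\nu$ be as in Lemma~\ref{lem:negative}, so that $|\eta(q)|\le q^2$, and let $b\ge1$. For $\tau\in[0,1)$, let $Q^1,Q^2$ be jointly Gaussian copies of $Q$ with cross-covariance $\tau\eta(\ip uv)/d$. Define
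\[
w(\tau):=\E\iint\ip uv^2\,d\nu_{Q^1}(u)\,d\nu_{Q^2}(v).
\]

\begin{lemma}[Chaos]\label{lem:chaos}
With $\tau_0:=1/(112b^2)$, we have $w(\tau_0^a)\le(7/d)^a$ for every $a\in(0,1]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:reg}, the polynomial truncations of $Q$ converge to $Q$ uniformly, in probability. The claimed bound does not depend on the degree, so we may assume that $\eta$ is a polynomial. Then $Q^i(u)=\ip{g^i}{\varphi(u)}$, where $\ip{\varphi(u)}{\varphi(v)}=\eta(\ip uv)/d$ and $g^1,g^2$ are finite-dimensional standard Gaussian vectors with correlation $\tau$.

\emph{Small correlation.} Given the fields, draw $u^1,u^2$ from $\nu_{Q^1}$ and $v^1,v^2$ from $\nu_{Q^2}$, all independently. The four overlaps $R_{ij}:=\ip{u^i}{v^j}$ have the same unconditional law. For $\lambda\ge0$, let $\Psi(\tau,\lambda):=\E e^{\lambda dR_{11}^2}$.

For smooth $F$ with bounded derivatives, Gaussian integration by parts gives $\partial_\tau\E F(g^1,g^2)=\sum_k\E\,\partial_{g^1_k}\partial_{g^2_k}F$. Differentiating the first Gibbs measure inserts the factor $bd(\varphi_k(u^1)-\varphi_k(u^2))$. Differentiating the second inserts $bd(\varphi_k(v^1)-\varphi_k(v^2))$. Summing over $k$, we obtain
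\[
\partial_\tau\Psi=b^2d\;\E\Bigl[e^{\lambda dR_{11}^2}\bigl(\eta(R_{11})-\eta(R_{12})-\eta(R_{21})+\eta(R_{22})\bigr)\Bigr].
\]
We have $|\eta(q)|\le q^2$ and $x^2e^{\lambda dy^2}\le x^2e^{\lambda dx^2}+y^2e^{\lambda dy^2}$. Therefore
\[
\partial_\tau\Psi\le7b^2d\,\E\bigl[R_{11}^2e^{\lambda dR_{11}^2}\bigr]=7b^2\,\partial_\lambda\Psi ,
\]
and $\tau\mapsto\Psi(\tau,\frac18-7b^2\tau)$ is nonincreasing on $[0,\tau_0]$.

At $\tau=0$, the points $u^1$ and $v^1$ are independent, and they are uniform on $\Sph'$ by rotation invariance. The even moments of $\sqrt{d-1}\,R_{11}$ are then at most those of a standard Gaussian variable. Hence $\Psi(0,\frac18)\le\E e^{(d-1)R_{11}^2/4}\le\sqrt2$. It follows that
\[
1+\frac d{16}\,w(\tau_0)\le\Psi\bigl(\tau_0,\tfrac1{16}\bigr)\le\sqrt2,\qquad\text{so}\qquad w(\tau_0)\le\frac7d .
\]

\emph{Large correlation.} Let $\Gamma(g^i):=\int uu^\top d\nu_{Q^i}(u)$, so that $w(\tau)=\E\operatorname{tr}[\Gamma(g^1)\Gamma(g^2)]$. Expanding the entries of $\Gamma$ in Hermite polynomials gives $w(\tau)=\sum_kw_k\tau^k$, where $w_k\ge0$ and $\sum_kw_k=\E\operatorname{tr}\Gamma^2\le1$. H\"older's inequality yields $w(\tau_0^a)\le w(\tau_0)^a$.
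\end{proof}

\subsection{Proof of Lemma~\ref{lem:negative}}

Write
\[
J(\sigma):=\int Q\,d\sigma-\frac{\KL(\sigma\|\nu)}{bd},\qquad \mathsf F:=\frac{\log\Part_b(Q)}{bd}.
\]
By \eqref{eq:gibbs}, $\mathsf F=\max_\sigma J(\sigma)=J(\nu_Q)$. We restrict this maximum to spread-out measures. The restriction barely changes the mean, and it greatly improves the concentration.

\emph{The free energy is close to the maximum.} A ball of radius $\delta\le1$ in $\Sph'$ has $\nu$-measure at least $(\delta/3)^d$. We integrate over the ball around a maximizer of $Q$ and apply Lemma~\ref{lem:reg} with $\delta=c\zeta^3$. This gives
\begin{equation}\label{eq:F}
\E\mathsf F\ge\E\max Q-C\sqrt{\delta\log(e/\delta)}-\frac{\log(3/\delta)}b\ge\E\max Q-\frac\zeta4 .
\end{equation}

\emph{A spread-out competitor.} Let $\tau:=e^{-c\zeta}$ and $Q^\tau:=\sqrt\tau\,Q+\sqrt{1-\tau}\,\tilde Q$, where $\tilde Q$ is an independent copy of $Q$. Define the random measure $\sigma_Q:=\E[\nu_{Q^\tau}\mid Q]$. The field $Q-\sqrt\tau\,Q^\tau$ is centered and independent of $Q^\tau$, and $Q^\tau$ has the law of $Q$. Therefore
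\[
\E\int Q\,d\sigma_Q=\sqrt\tau\,\E\int Q\,d\nu_Q .
\]
By convexity, $\E\KL(\sigma_Q\|\nu)\le\E\KL(\nu_Q\|\nu)$. If the constant in $\tau$ is small enough, these two facts and Lemma~\ref{lem:reg} give
\begin{equation}\label{eq:J}
\E J(\sigma_Q)\ge\E\mathsf F-(1-\sqrt\tau)\,\E\sup|Q|\ge\E\mathsf F-\frac\zeta4 .
\end{equation}

Let $I(\sigma):=\iint\ip uv^2\,d\sigma(u)\,d\sigma(v)$. Two copies of $Q^\tau$ that are independent given $Q$ have correlation $\tau$, so $\E I(\sigma_Q)=w(\tau)$. Apply Lemma~\ref{lem:chaos} with $a=c\zeta/\log(112b^2)$, for which $\tau_0^a=\tau$. The hypothesis $\log d\ge C\zeta^{-1}\log^2b$ gives $w(\tau)\le b^{-6}$. By Markov's inequality, $\PP(I(\sigma_Q)>b^{-2})\le b^{-4}$.

\emph{Concentration.} Define
\[
T:=\sup\bigl\{J(\sigma):\ I(\sigma)\le b^{-2},\ \KL(\sigma\|\nu)<\infty\bigr\}\le\mathsf F .
\]
The uniform measure is admissible, because $I(\nu)=1/(d-1)\le b^{-2}$. Hence $T\ge-\sup|Q|$. Since also $J(\sigma_Q)\le\sup|Q|$, we have
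\[
T\ge J(\sigma_Q)-2\sup|Q|\cdot\mathbf 1\{I(\sigma_Q)>b^{-2}\}.
\]
Cauchy--Schwarz, Lemma~\ref{lem:reg}, \eqref{eq:F} and \eqref{eq:J} now give
\[
\E T\ge\E\max Q-\frac\zeta2-Cb^{-2}\ge\E\max Q-\frac{3\zeta}4 .
\]

For each admissible $\sigma$, the variable $J(\sigma)$ is Gaussian with variance
\[
\frac1d\iint\eta(\ip uv)\,d\sigma(u)\,d\sigma(v)\le\frac{I(\sigma)}d\le\frac1{b^2d}.
\]
The supremum defining $T$ can be taken over a countable family, because the space of continuous functions on $\Sph'$ is separable. Gaussian concentration therefore yields
\[
\E\,\Part_b(Q)^{-1}\le\E e^{-bdT}\le\exp\Bigl(-bd\,\E T+\frac d2\Bigr)\le\exp\bigl(-bd\,(\E\max Q-\zeta)\bigr),
\]
where the last step uses $1/(2b)\le\zeta/4$. \qed

\end{document}
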